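\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{propo}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem*{nb}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\q}[1]{\mathcal{#1}}
\newcommand{\ep}{\epsilon}
\newcommand{\rot}{\mathsf R}
\newcommand{\tm}{\mathsf t}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{#1}\par\nopagebreak\smallskip}

\title{\textbf{Structure of the blow-up set for the semilinear heat equation in the plane}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
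\maketitle

\begin{abstract}
Let $u$ be a solution of $\partial_tu=\Delta u+|u|^{p-1}u$ in $\R^2$, with $p>1$, which blows up in finite time and is not constant in space. We prove, with no further assumption, that its blow-up set is a locally finite union of points and curves. Near a non-isolated blow-up point $a$ of profile order $m(a)$, the set consists of at most $m(a)/2$ arcs passing through $a$. They are real analytic away from $a$ and have Puiseux expansions at $a$ to all orders, without logarithms. If $m(a)=2$, the set is an analytic curve. In particular, a segment, a Cantor set or a convergent sequence with its limit is never a blow-up set. This strengthens a theorem of Merle and Zaag on the first order behavior of sequences of blow-up points.
\end{abstract}

\section{Introduction}
We study the semilinear heat equation in two space dimensions,
\begin{equation}\label{equ}
\partial_tu=\Delta u+|u|^{p-1}u,\qquad u(0)\in L^\infty(\R^2),\qquad p>1.
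\end{equation}
Every exponent is Sobolev subcritical here, and no sign is imposed on $u$. Throughout, $u$ blows up at a finite time $T$ and is different from $\pm\kappa(T-t)^{-\frac1{p-1}}$, where $\kappa=(p-1)^{-\frac1{p-1}}$. Its blow-up set is the closed set
\[
\q S=\{a\in\R^2\;|\;|u(a,t)|\to\infty\mbox{ as }t\to T\}.
\]
One-dimensional and radial solutions show that $\q S$ may contain lines or circles, and Vel\'azquez \cite{Viumj} proved that it has locally finite length. Our aim is to determine its local structure.

\medskip

Let us recall the results that we use. Blow-up is of type I by Giga, Matsui and Sasayama \cite{GMS}, and the Liouville theorem of Merle and Zaag \cite{MZ98,MZ00} gives, for every $\ep>0$,
\begin{equation}\label{ode}
|\Delta u|\le\ep|u|^p+C_\ep\quad\mbox{on }\R^2\times[T/2,T).
\end{equation}
For $a\in\q S$, the similarity variables are
\[
w_a(y,s)=(T-t)^{\frac1{p-1}}u(x,t),\qquad y=\frac{x-a}{\sqrt{T-t}},\qquad s=-\log(T-t).
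\]
After replacing $u$ by $-u$ if necessary, $w_a\to\kappa$ by Giga and Kohn \cite{GK}. Let $h_j=e^{-\partial_\xi^2}\xi^j$ be the Hermite polynomials and $\rho=e^{-|y|^2/4}/4\pi$. By Vel\'azquez \cite{Vtams} and Filippas and Liu \cite{FL} (see also \cite{Z02}, and \cite{MZ00,MZ21} for solutions which change sign), the following alternative holds in $L^2_\rho$ as $s\to\infty$:\\
- either, after a rotation, for some $l\in\{1,2\}$ and $\delta>0$,
\begin{equation}\label{A2}
w_a-\kappa=-\frac\kappa{4ps}\sum_{i=1}^lh_2(y_i)+O(s^{-1-\delta});
\end{equation}
- or, for an even integer $m\ge4$ and a nonzero nonnegative form $\sum C_jy_1^{m-j}y_2^j$,
\begin{equation}\label{Am}
w_a-\kappa\sim-e^{(1-\frac m2)s}\sum_{j=0}^mC_jh_{m-j}(y_1)h_j(y_2).
\end{equation}
The \emph{profile order} $m(a)$ is $2$ in the first case and $m$ in the second. If $l=2$, or if the form is definite, then $a$ is isolated in $\q S$ \cite{Vcpde}.

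\medskip

Two kinds of results are known at non-isolated points. When $m(a)=2$, Zaag \cite{Z02,Z06} proved that $\q S$ is a $C^2$ curve near $a$, \emph{provided} it contains a continuous curve passing through $a$. Ghoul, Nguyen and Zaag \cite{GNZ} extended this to higher codimension. When $m(a)\ge4$, Merle and Zaag \cite{MZ21} considered blow-up points $a_n\to a=0$. They proved that, along a subsequence and in a suitable frame,
\begin{equation}\label{MZ}
\mbox{either }a_{n,1}=o(a_{n,2}^2)\quad\mbox{or}\quad a_{n,1}\sim L\,a_{n,2}^\beta|\log a_{n,2}|^\alpha,
\end{equation}
with finitely many possible rational $\alpha$ and $\beta$. They later constructed isolated blow-up points with a degenerate form \cite{MZ22}. These works do not decide whether a non-isolated point lies on a curve of blow-up points, or whether such a curve can stop.

The same question arises for mean curvature flow in $\R^3$, where White \cite{W} conjectured that the singular set consists of isolated points and curves. Sun, Wang and Xue \cite{SWX} obtain containment in $C^{2,\alpha}$ submanifolds, while Tsiamis \cite{Ts} produces arbitrary closed singular sets after a smooth perturbation of the ambient metric.

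\medskip

We first attach a formal power series to every point of order $m\ge4$.
\begin{propo}[A formal profile]\label{propF}
Let $a\in\q S$ with $m(a)\ge4$. There is a real formal power series $\hat F(x_1,x_2)$, vanishing to order exactly $m(a)$, with the following property. For every $E>0$, every sufficiently long truncation $F$ of $\hat F$ satisfies $F(x)\ge-|x|^E$ near $0$, and
\[
|u(a+x,t)|\sim\kappa\big(T-t+F(x)\big)^{-\frac1{p-1}}\quad\mbox{as }(x,t)\to(0,T)\mbox{ with }T-t\ge|x|^E.
\]
\end{propo}
Thus $\q S$ is infinitely close to the formal curve $\hat F=0$. Our main result says that each real branch of this formal curve is realized by exactly one true curve of blow-up points. It also covers the case $m(a)=2$.
\begin{thm}[Local structure of the blow-up set]\label{main}
Every $a\in\q S$ has a neighborhood in which $\q S=\{a\}\cup\Gamma_1\cup\dots\cup\Gamma_n$ for some $n\ge0$, where:\\
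(i) Each $\Gamma_i$ is a simple arc. In an orthonormal frame centered at $a$, it is parametrized for $\zeta$ near $0$ by $(\gamma_i(\zeta),\zeta^{q_i})$, where $q_i\ge1$ is an integer and $\gamma_i=O(\zeta^{q_i+1})$ is $C^\infty$, and real analytic for $\zeta\ne0$. Any two of the $2n$ half-arcs meet only at $a$, with a finite order of contact.\\
(ii) The profile order has a constant value $m_i$ on $\Gamma_i\setminus\{a\}$, and $\sum_iq_im_i\le m(a)$.\\
(iii) If $m(a)=2$, either $a$ is isolated or $\q S$ is a real analytic curve near $a$.\\
(iv) If $m(a)\ge4$, the Taylor series of the $\Gamma_i$ are exactly the real branches of $\hat F=0$, and the $m_i$ are their multiplicities in $\hat F$. In particular, $a$ is isolated if and only if $\hat F$ has no real branch.
\end{thm}
\begin{coro}[Consequences]\label{cor}
(i) In \eqref{MZ}, one always has $\alpha=0$, and $\beta\in(1,2]$ has denominator at most $m(a)/2$.\\
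(ii) If $\q S$ is compact, it is a finite graph whose vertices all have even degree. If moreover $\R^2\setminus\q S$ is connected, then $\q S$ is finite.
\end{coro}
\begin{nb}
For $\beta<2$, item (i) leaves $\frac32$ when $m(a)=4$, and $\frac43,\frac32,\frac53$ when $m(a)=6$. These are the values found in \cite{MZ21}. Item (ii) excludes segments, Cantor sets and countably infinite compact sets.
\end{nb}
\begin{nb}
One-dimensional solutions give equality in Theorem \ref{main} (ii). We do not construct solutions with cusps or crossings, and we do not claim that $\gamma_i$ is analytic at $\zeta=0$ when $m(a)\ge4$. Dimensions three and higher are not treated.
\end{nb}

Here is the plan of the proof. To a point $x$ we associate an \emph{exit time}, which measures how long $w_x$ behaves as it would at a blow-up point of a given order. At distance $r$ from $a$ on a formal branch, this time exceeds every multiple of $|\log r|$ (Section \ref{secF}). We must show that it is infinite. Section \ref{secgev} gives the lower bound $r^{-\delta}$. Section \ref{secdef} expresses the exit time through a holomorphic function of the position on the branch. In Section \ref{secPL}, we continue this function to sectors wide enough for a Phragm\'en--Lindel\"of argument, and reach $r^{-K}$ for all $K$. Section \ref{secprop} gives a Harnack inequality for the exit time, so that it grows at most like a power of $1/r$ unless it is infinite. We conclude in Section \ref{secend}.

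Several tools are borrowed. Reading $w_x$ from $w_a$ by a translation is the basic device of \cite{MZ21}. Following $w_x$ along an orbit of the ODE goes back to Herrero and Vel\'azquez \cite{HV} and is central in \cite{MZ22}. The expansion in Section \ref{secF} is of the type introduced by Weiss, Tabor and Carnevale \cite{WTC}. We also use the Lyapunov--Perron method, almost holomorphic extensions as in Dyn'kin \cite{Dy}, and Gaussian kernels on totally real surfaces as in Baouendi and Treves \cite{BT}. Raising $K$ on narrower and narrower sectors is modeled on the relative Watson lemma of multisummability theory \cite{MR}.

\section{The equation in logarithmic similarity variables}\label{secset}
We take $a=0$ with $u(0,t)\to+\infty$, write $m=m(0)$, and use $\tau=T-t$ as the time variable. The positive constants $c,C,\delta$ may change from line to line. The dot product on $\CC^2$ is bilinear, so that complex rotations preserve the Laplacian. We often use the two-constants theorem: a holomorphic function which is bounded by $1$ in a complex ball with real center, and by $\eta$ at its real points, is bounded by $\eta^{1/2}$ in a fixed smaller ball.

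\subsection{Localization and the exit time}
By \eqref{ode}, $u\ge1$ and $|\Delta u|\le u^p/2$ in a neighborhood of $(0,T)$. There, $V=\log((p-1)u^{p-1})$ satisfies, with $c_p=\frac1{p-1}$,
\begin{equation}\label{eqV}
-\partial_\tau V=\Delta V+c_p\nabla V\cdot\nabla V+e^V,\qquad\tau e^V\le2,\qquad\sqrt\tau|\nabla V|\le C.
\end{equation}
The first bound follows by integrating $\partial_tu\ge u^p/2$. The second follows from the elliptic Harnack and gradient estimates, since $|\Delta u|\le Cu/\tau$. In similarity variables, $v=V+\log\tau$ solves
\begin{equation}\label{eqv}
\partial_sv=\q Lv+c_p\nabla v\cdot\nabla v+e^v-1-v,\qquad\q L=\Delta-\tfrac12y\cdot\nabla+1.
\end{equation}
Fix a large $C_1$, and call a complex-valued $v$ (or the corresponding $V$) \emph{tame} where $\Re v\le C_1$ and $|\nabla v|\le C_1$. Fix $C_2\gg C_1$, and multiply $e^v$ and $\nabla v\cdot\nabla v$ by smooth cut-offs of $\Re v$ and $|\nabla v|$ respectively, equal to $1$ up to $C_2$. The resulting \emph{truncated equation} has a globally Lipschitz nonlinearity. It agrees with \eqref{eqv} in the \emph{holomorphic range} $\Re v\le C_2$, $|\nabla v|\le C_2$.

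For a small $\varpi>0$, let
\[
\|v\|=\sup_ye^{-\varpi|y|^2}(|v|+|\nabla v|).
\]
The estimates of this section hold for every sufficiently small $\varpi$. Fix the time step $\sigma=5$. The difference of two solutions of the truncated equation solves a linear equation with bounded lower order coefficients, so Duhamel's formula gives Gaussian bounds. A bound $e^{\varpi|y|^2}$ on this difference and its gradient therefore becomes $C\exp(\min(1,2e^{-s})\varpi|y|^2)$ after a time $s\le2\sigma$, and sources are propagated in the same way. The gain in the weight absorbs the products occurring in Duhamel's formula. This gives the first three of the following rules.

\smallskip\noindent\textbf{(R1)} For $\sigma\le s\le2\sigma$, the flow is $v\mapsto e^{s\q L}v+\q Q(v)$, where $\q Q$ is $C^1$ in the real sense,
\[
\|\q Q(v)-\q Q(v')\|\le C(\|v\|+\|v'\|)\|v-v'\|,
\]
and $\q Q(v)$ equals its quadratic Duhamel term up to $O(\|v\|^3)$. Differences grow at most like $Ce^{Cs}$. After one step, a bounded translation in $y$ costs only a constant.

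\smallskip\noindent\textbf{(R2)} A source of size $R^C$ supported in $|y|\ge R$ changes one step, and its Lipschitz constant, by $O(e^{-cR^2})$. This is the cost of cutting off a solution known only on a ball of radius comparable to $R$. Norms of such solutions are always taken after this cut-off.

\smallskip\noindent\textbf{(R3)} The function $v(y+y_0e^{s/2},s)$ solves the same equation as $v$. Hence, at time $s$ and on $|y|\le R$, the difference of two solutions and its gradient are at most $R^C$ times the norm of the difference at time $s-2\log R-\sigma$. For $s\le2\log R+2\sigma$, they are at most $R^C$ times the $C^1$ norm of the initial difference on $|y|\le2R$, plus $O(e^{-cR^2})$ if this difference is polynomially bounded elsewhere.

\smallskip\noindent\textbf{(R4)} There is $c_*>0$ such that a solution in the holomorphic range on $\{|y|\le2\}\times[s-1,s]$ extends holomorphically at time $s$ to $|y|<c_*$, with oscillation at most $C\min(1,\sup(|v|+|\nabla v|))$. This is interior analyticity in space for parabolic systems \cite{Fr}, applied to $v$ divided by the supremum when the latter is small. Holomorphic dependence on parameters passes to the extension.

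\smallskip
Let $\ep_0$ be small, $R_0$ large, and $\chi_0$ a cut-off equal to $1$ on $B_{R_0}$ and supported in $B_{2R_0}$. After a parabolic rescaling, we may define, for small $x$ and $s\ge0$,
\[
v_x(y,s)=\chi_0(ye^{-s/2})V(x+ye^{-s/2},e^{-s})-s.
\]
This function is tame and solves \eqref{eqv} with a bounded source $\mathsf S_x$ supported in $|y|\ge R_0e^{s/2}$. After a fixed time, $e^{s\q L}$ maps $L^2_\rho$ into our weighted space. So \eqref{A2} and \eqref{Am}, multiplied by $(p-1)/\kappa$, hold for $v_0$ in the norm $\|\cdot\|$. Also, \eqref{ode} gives $w_x\le\kappa+o(1)$, $w_x(0,s)\to\kappa$ and $\Delta w_x\to0$, uniformly for $x\in\q S$ near $0$. By the strong maximum principle, the convergence $w_x\to\kappa$ is then uniform in such $x$. Rescaling further, we may assume that for all $s\ge0$,
\begin{equation}\label{norm}
\|v_0(s)\|\le\tfrac12\ep_0e^{(1-\frac m2)s},\qquad\|v_x(s)\|\le\ep_0\quad\mbox{for }x\in\q S\mbox{ near }0.
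\end{equation}
For an integer $1\le k\le m/2$, the \emph{exit time} of $x$ is
\[
\q T_k(x)=\sup\big\{N\;\big|\;\|v_x(s)\|\le\ep_0\min(1,e^{(\frac54-k)s})\mbox{ for }0\le s\le N\big\}.
\]

\subsection{Corrected orbits}
Let $\Pi$ be the $L^2_\rho$ projection onto polynomials of degree less than $2k$. The eigenvalue of $\q L$ on Hermite polynomials of degree $j$ is $1-\frac j2$, so that for $s\ge0$,
\begin{equation}\label{dich}
\|e^{s\q L}(1-\Pi)\|\le Ce^{(1-k)s},\qquad\|e^{-s\q L}\Pi\|\le Ce^{-(\frac32-k)s}.
\end{equation}
In this subsection, times are multiples of $\sigma$. Elsewhere they are tacitly rounded when necessary.
\begin{lem}\label{LP}
Suppose that $d(s+\sigma)=e^{\sigma\q L}d(s)+f(s)+e(s)$ for $0\le s<L$, with $\|f(s)\|\le\ep(s)\|d(s)\|$ and $\ep(s)\le C\ep_0$.\\
(i) If $\frac1{100}\le\omega-(1-k)\le\frac13$, then
\[
\|d(s)\|\le Ce^{\omega s}\Big(\|(1-\Pi)d(0)\|+e^{-\omega L}\|\Pi d(L)\|+\sum_{s'}e^{-\omega s'}\|e(s')\|\Big).
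\]
(ii) The same holds for $\omega=1-k$, with $C$ replaced by $C\exp(C\sum\ep(s'))$.\\
(iii) If $e=0$ and $\Pi d(L)=0$, then $\|\Pi d(s)\|\le C\ep_0\|(1-\Pi)d(s)\|$.
\end{lem}
\begin{proof}
Sum the $(1-\Pi)$ part forward and the $\Pi$ part backward. The contribution of $f$ is a contraction for the norm $\sup e^{-\omega s}\|d(s)\|$, which gives (i). Inserting (i), started at time $s$, in the backward sum gives (iii).

For (ii), use an equivalent norm for which the constants in \eqref{dich} equal $1$. Let $X$ and $Y$ be the norms of the $\Pi$ and $(1-\Pi)$ parts of $e^{(k-1)s}d$. The linear flow multiplies $X$ by at least $e^{\sigma/2}$ and does not increase $Y$. So $X-Y$ cannot decrease while it is positive, except through $e$. Thus $X\le Y+X(L)+C\sum e^{(k-1)s'}\|e(s')\|$, and Gronwall's lemma for $Y$ concludes.
\end{proof}
Compose $\q Q$ with the radial retraction onto the ball $\|v\|\le2\ep_0$. Given $g$, a horizon $L$ and a final value for $\Pi W(L)$, the same contraction yields a unique orbit $W$ with $(1-\Pi)W(0)=(1-\Pi)g$. We call it the \emph{corrected orbit} of $g$, and we call the polynomial $\Psi=g-W(0)$ the \emph{defect}. If $\|W\|\le2\ep_0$ at all steps, then $W$ is a solution of the truncated equation. By (iii), $\Psi-\Pi g$ is a $C\ep_0$-Lipschitz function of $g$. If $v$ is an orbit issued from $g$, up to errors $e$, then (i) gives, for $N\le L$,
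\begin{equation}\label{small}
\|\Psi\|\le Ce^{(k-\frac43)N}(\|v(N)\|+\|W(N)\|)+Ce^{CN}\sup\|e\|.
\end{equation}
\begin{lem}\label{dbar}
Let $L$ be large. Suppose that $g$ and the source, if any, depend holomorphically on parameters, with derivatives bounded by $e^L$. If $\|W\|\le\ep_0$ and $W$ stays in the holomorphic range for $|y|\le\sqrt L\log L$, then $\|\bar\partial\Psi\|\le e^{-L\log L}$.
\end{lem}
\begin{proof}
By the implicit function theorem, $W$ is $C^1$ in the parameters, and by Lemma \ref{LP} its derivatives are $O(e^{CL})$. By (R2), the differential of each step is $\CC$-linear up to $O(e^{-cL\log^2L})$. So Lemma \ref{LP} (i) applies to $\bar\partial W$, with zero boundary values and errors $O(e^{CL-cL\log^2L})$.
\end{proof}

\subsection{Complex contours and the ODE regime}
A \emph{contour} is a graph $\Gamma=\{x+if(x)\}\subset\CC^2$ where $f$ is $\frac12$-Lipschitz. On it, $\Re(z-z')^2\ge\frac35|z-z'|^2$, so the heat kernel satisfies Gaussian bounds. An open set $\Omega\subset\CC^2$ is \emph{admissible} if each of its points lies on a contour obtained from $\R^2$ by a deformation through contours which takes place in a compact subset of $\Omega$.

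Let $h$ be bounded on $\Omega\cup\R^2$ and holomorphic in $\Omega$. By Cauchy's theorem, the entire function $e^{t\Delta}h$ is given on such a contour by the integral over that contour. Thus $e^{t\Delta}$ and $\sqrt t\,\nabla e^{t\Delta}$ are bounded for the supremum norm on $\Omega\cup\R^2$. Picard iteration for $\chi_0V$ then gives a continuation rule.

\smallskip\noindent\textbf{(R5)} If $V$ is holomorphic and tame at time $s$ on an admissible set near the origin, then it remains holomorphic there, and in the holomorphic range, until time $s+c$.

\smallskip
In the next lemma, $v$ solves the truncated equation either on $\R^2$, or on a contour $\Gamma$ as above with $y\in e^{s/2}(\Gamma-z)$ and $z\in\Gamma$.
\begin{lem}[Stability of ODE orbits]\label{lemode}
There is $\eta_0>0$ with the following property. Let $g\in\CC\setminus\{0\}$ satisfy $|1+ge^s|\ge\frac1{100}(1+|g|e^s)$ on $[0,s_1]$. Suppose that $\|v(0)+\log(1+g)\|\le\eta\min(1,|g|)$ with $\eta\le\eta_0$, and that the source contributes at most $\eta\min(1,|g|)e^{-s}$ to the step at time $s$. Then
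\[
\|v(s)+\log(1+ge^s)\|\le C\eta\min(1,|g|e^s)\quad\mbox{on }[0,s_1].
\]
In particular, $v$ is tame at $y=0$.
\end{lem}
\begin{proof}
Put $\bar v=-\log(1+ge^s)$ and $\omega=-\bar v'$, so that $\omega'=e^{\bar v}\omega$ and $|\omega|\asymp\min(1,|g|e^s)$. Write $v=\bar v+\omega f$ and $\ell=1+\log_+(|g|e^s)$. The truncated exponential is bounded. Its second order Taylor remainder at $\bar v$, for an increment $d$, is therefore at most $C|d|^2/\ell^2$, as one sees by separating the cases $|d|\le\ell/2$ and $|d|>\ell/2$. Hence, apart from the source,
\[
|\partial_sf-(\q L-1)f|\le C(\ep(s)|f|^2+|\nabla f|^2),\qquad\ep=|\omega|/\ell^2,\qquad\textstyle\int\ep\,ds\le C.
\]
The flow of $\q L-1$ is uniformly bounded, and makes gradients decay like $e^{-s/2}$. Let $X_j=\|f(j\sigma)\|$, and let $Y_j$ be the gradient part of this norm. The nonlinear contribution to step $j$ is $O(\ep(j\sigma)X_j^2+Y_j^2)$. Therefore
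\[
X_n+\sum_{j\le n}Y_j\le C\eta+C\sum_{j<n}(\ep(j\sigma)X_j^2+Y_j^2),
\]
and the left-hand side is at most $2C\eta$ by induction.
\end{proof}
Finally, let $-\beta(v)$ be the coefficient of $h_{2k}(y_1)$ in $v$, and define the cone
\[
\q C_\eta=\{v\;|\;0<|\beta(v)|\le\eta^2,\ \|v+\beta(v)h_{2k}(y_1)\|\le\eta|\beta(v)|\}.
\]
If $v\in\q C_\eta$, $y_0=(\pm A,y_{0,2})$ and $g=\beta(v)A^{2k}$, then, with $\varpi$ replaced by $2\varpi$,
\begin{equation}\label{exit}
\|v(y_0+\cdot)+\log(1+g)\|\le\big(C/A+C(y_0)\eta\big)|g|.
\end{equation}
We fix $A$ large. For small $\eta$, Lemma \ref{lemode} then applies at $y_0$.

\section{Existence of a formal profile when $m\ge4$}\label{secF}
Here we prove Proposition \ref{propF}, in a quantitative form, and describe the branches of $\hat F$. From now on, $r>0$ is a small parameter. The notation $O(r^M)$ means that, all other exponents being fixed, $M$ can be made arbitrarily large by truncating all formal series at a high enough order.

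\step{Step 1: An approximate solution}
Let $F=O(|x|^4)$ be a polynomial and $\psi=\tau+F(x)$. We look for an approximate solution of the equation in \eqref{eqV} of the form
\[
V^F=-\log\psi+V_1+\dots+V_J,
\]
where $V_j$ is a universal linear combination of terms
\[
(\log\psi)^i\prod_{n=1}^l\psi^{|\alpha_n|/2-1}\partial^{\alpha_n}F,\qquad|\alpha_n|\ge1,\quad\sum|\alpha_n|=2j.
\]
Collecting the terms with $2j$ derivatives gives $-\partial_\psi V_j-V_j/\psi=R_j$, where $R_j$ is determined by the previous terms. We take $V_j=-\psi^{-1}\int\psi R_j\,d\psi$, with no constant of integration. For instance, $V_1=\Delta F-(1+c_p)\psi^{-1}\log\psi\,\nabla F\cdot\nabla F$. Logarithms occur only when $l\ge2$. For large $J$, the part of $V^F$ which is linear in $F$ is $-\tau^{-1}e^{-\tau\Delta}F$.

Call $(z,\tau)\in\CC^3$ \emph{regular} if, for fixed $E$ and $c>0$,
\[
|z|+|\tau|\le r^c,\quad|\tau|\ge r^E,\quad|\psi|\ge c|\tau|,\quad|\arg(\psi/\tau)|\le\pi-c,\quad|\nabla F|^2\le r^c|\psi|.
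\]
At such points, $|\psi|^{|\alpha|/2-1}|\partial^\alpha F|\le Cr^{\delta|\alpha|}$ for all $|\alpha|\ge1$. Hence $V^F=-\log\psi+O(r^\delta)$, and $u^F=\kappa e^{c_pV^F}$ solves \eqref{equ} up to $O(r^M)$. Taylor's formula shows that regularity extends to the ball of radius $|\tau|^{1/2}|\log r|$ around $z$. Since $|D^2F|\le C|z|^2$, it also shows that
\begin{equation}\label{shift}
\begin{gathered}
\mbox{if $|z|\le Cr$ and $|\nabla F|^2\le Cr^2|\psi|$, regularity is preserved}\\
\mbox{by shifts of $z$ which are $O(r)$ and $o(|\tau|^{1/2}/r)$.}
\end{gathered}
\end{equation}

\step{Step 2: Choice of the series}
Let $v^F=V^F+\log\tau$, cut off at $|y|=s$. Suppose that $F_n$ has degree at most $n$ and that $d=v_0-v^{F_n}$ is $O(e^{(1-\frac{n+1}2+\frac1{10})s})$ in norm. This is true for $n=3$ with $F_3=0$. By (R1) and (R2), for large $J$,
\[
d(s+\sigma)=e^{\sigma\q L}d(s)+O(e^{-s}\|d(s)\|)+O(e^{-Ms}).
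\]
Sum the modes of degree at most $n+1$ from infinity, and the other modes forward. This gives
\[
d=e^{(1-\frac{n+1}2)s}\sum_{|\alpha|=n+1}c_\alpha h_{\alpha_1}(y_1)h_{\alpha_2}(y_2)+O(e^{(1-\frac{n+2}2+\frac1{10})s}).
\]
Set $F_{n+1}=F_n-\sum c_\alpha x^\alpha$. The linear part of $v^F$ absorbs the sum, and the change in its nonlinear part is smaller by a factor $s^Ce^{-s}$. This defines $\hat F$, which has order $m$ by \eqref{Am}. For long truncations, $\|v_0-v^F\|=O(e^{-Ms})$.

\step{Step 3: Positivity and comparison at real points}
We claim that, for real $x$ and $\tau$,
\begin{equation}\label{real}
V-V^F=O(r^M)\quad\mbox{if }|x|+\tau\le r^{1/5}\mbox{ and }\tau\ge r^E,
\end{equation}
together with its derivatives. If $|x|^2\le\tau$, this is Step 2. Otherwise, center the similarity variables at $x$, start at time $|x|^2$, and cut off at $|y|=|\log r|$. Rules (R1) and (R2) give \eqref{real}, with a harmless loss $r^{-CE}$, as long as $(x,\tau)$ remains regular. It remains to prove regularity.

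Suppose that $F(x')<-r^{E}$ at some point with $|x'|=r$, and let $x$ minimize $F(x)e^{-|x|^2/r^2}$. Then $|x|\le Cr|\log r|^{1/2}$, $F(x)\le-r^E/e$, and $|\nabla F(x)|^2=4|x|^2F(x)^2/r^4\le r|F(x)|$. So $(x,\tau)$ is regular down to $\tau=\frac43|F(x)|$. At that time $\tau e^V=4+o(1)$, which contradicts \eqref{eqV}.

Since $E$ is arbitrary, $F\ge-|x|^M$. The usual gradient inequality for nonnegative functions, with $|D^2F|\le C|x|^2$, now gives $|\nabla F|^2\le C|x|^2(F+C|x|^M)$. Thus all points in \eqref{real} are regular. This proves \eqref{real} and Proposition \ref{propF}.

\step{Step 4: The branches}
Let $P_m$ be the leading form of $\hat F$. Around each half-line on which $P_m$ vanishes, take a thin cone, written $|x_1|\le\ep_1x_2$ in its own orthonormal frame. Outside these disjoint cones, $F\asymp|x|^m$.

In a cone, apply Hensel's lemma in the variables $(x_1/x_2,x_2)$, and then the Newton--Puiseux theorem. By Step 3, the real roots have even multiplicity. After truncation, we obtain
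\begin{equation}\label{fact}
F=U\prod_{j=1}^{m/2}Q_j+O(|x|^M),\qquad Q_j=x_2^2\ \mbox{ or }\ Q_j=(x_1-a_j(x_2))^2+b_j(x_2)^2.
\end{equation}
Here $U>0$ is analytic in $(x_1/x_2,x_2)$, and $a_j,b_j$ are real Puiseux polynomials of order greater than $1$. The identity extends to complex points where $\arg x_2$ is bounded and $x_1/x_2$ is close to $[-\ep_1,\ep_1]$.

A \emph{real half-branch} is a series $\gamma=a_j$ for which the formal series $b_j$ vanishes. Let $2k$ be its multiplicity. Put $Z(\zeta)=(\gamma(\zeta),\zeta)$ and $\mathsf m=(1+\gamma'^2)^{1/2}$, and let $\rot(\zeta)$ be the rotation with columns $(1,-\gamma')/\mathsf m$ and $(\gamma',1)/\mathsf m$. For $|\zeta|\asymp r$,
\begin{equation}\label{tay}
F(Z+\rot x)=\mathsf b(\zeta)x_1^{2k}+O(|x|^{2k+1})+O(r^M),\qquad\mathsf b\sim\mathsf b_0\zeta^{n_0},\quad\mathsf b_0>0,
\end{equation}
with $n_0\ge2$ if $k=1$. Let $|\tau|$ be a high power of $r$, and use the similarity variables $z=Z+\tau^{1/2}\rot y$, on a disc of regular points of radius between $|\log r|$ and a fixed power of $1/r$. By \eqref{tay} and Step 1,
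\begin{equation}\label{coneF}
v^F\in\q C_{o(1)},\qquad\beta(v^F)\sim\tau^{k-1}\mathsf b(\zeta),\qquad\|\partial_{y_2}v^F\|\le|\tau|^{1/4}|\beta(v^F)|.
\end{equation}
\begin{lem}\label{lemlog}
Fix a large $E$.\\
(i) If $4|\log r|\le N\le E|\log r|$ and $|x-Z(r)|\le e^{-N/2}$, then $\q T_k(x)\ge N$.\\
(ii) If $|x|=r$ and $\q T_k(x)\ge E|\log r|$ for some $k$, then $x$ is within $r^{cE}$ of a real half-branch.
\end{lem}
\begin{proof}
(i) For bounded $s$, use \eqref{norm} and continuity. For $s\le2|\log r|$, $v_x$ is a bounded translate of $v_0$, up to the cut-off. For larger $s\le N$, \eqref{real} and \eqref{tay} give $\|v_x\|\le s^Ce^{(1-k)s}$, and $\|v_x\|=o(1)$ if $k=1$.

(ii) By \eqref{real} at $\tau=r^E$, we have $|F(x)|\le Cr^E$. The claim follows from \eqref{fact}.
\end{proof}
Fix $M_1$ larger than all orders of contact between distinct half-branches, and set
\[
\q T_\gamma(r)=\sup\{\q T_k(x_1,r)\;|\;|x_1-\gamma(r)|\le r^{M_1}\}.
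\]

\section{A first power lower bound on the exit time}\label{secgev}
In this section, we pass from logarithmic to power lower bounds.
\begin{prop}\label{gev}
There is $\delta>0$ such that, for all small $r>0$:\\
(i) If $m\ge4$, then $\q T_\gamma(r)\ge r^{-\delta}$ for every real half-branch $\gamma$.\\
(ii) If \eqref{A2} holds with $l=1$ and $0$ is not isolated in $\q S$, then, after possibly reversing the $x_2$-axis, $\q T_1(x_1,r)\ge r^{-\delta}$ for some $x_1=o(r)$.
\end{prop}
\begin{proof}
In case (ii), we take $k=1$. We proceed in 3 steps.

\step{Step 1: An almost holomorphic defect}
Let $L=r^{-\delta}$. By (R4), the data $v_z(0)$ and the sources $\mathsf S_z(s)$, $s\le2\log L$, are holomorphic in $z\in\CC^2$ for $|z|\le r$. They differ from their values at $z=0$ by $O(rL^C)$. For later times, we use the source $\mathsf S_0$. For real $z$, this substitution has an effect $O(e^{-cL^2})$ by (R2).

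Let $W_z$ be the corrected orbit of $v_z(0)$ with horizon $L$ and final value $\Pi v_0(L)$, and let $\Psi_r(z)$ be its defect. We have $W_0=v_0$ and $\sum_{s\le L}\|v_0(s)\|\le C\log L$. Lemma \ref{LP} (ii) and continuity in $z$ give, for small $\delta$,
\[
\|W_z(s)-v_0(s)\|\le rL^Ce^{(1-k)s}.
\]
By (R3), $W_z$ is in the holomorphic range for $|y|\le L$, so Lemma \ref{dbar} applies. Taking an iterated Cauchy integral, we change $\Psi_r$ by $O(e^{-L})$ and make it holomorphic for $|z|\le r/4$.

At real points, Lemma \ref{LP} (i) with $\omega=\frac43-k$ gives $\|\Psi_r-\Psi_{r/2}\|\le e^{-cL}$. By the two-constants theorem, a similar bound holds for complex $|z|\le cr$. Gluing the $\Psi_r$ with a dyadic partition of unity in $|z|$, we obtain a $C^\infty$ map $\tilde\Psi$ near $0\in\CC^2$, real at real points. After decreasing $\delta$, $\bar\partial\tilde\Psi$ and each of its derivatives are $O(e^{-|z|^{-\delta}})$. Moreover, for real $x$ and $1\ll N\le|x|^{-\delta}$,
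\begin{equation}\label{equiv}
\q T_k(x)\ge N\ \Rightarrow\ \|\tilde\Psi(x)\|\le e^{-cN},\qquad\quad\|\tilde\Psi(x)\|\le e^{-N}\ \Rightarrow\ \q T_k(x)\ge cN.
\end{equation}
The first implication is \eqref{small}. The second follows from $\|v_x(s)-W_x(s)\|\le Ce^{Cs-N}$ and \eqref{norm}.

\step{Step 2: A formal root}
Let $\hat\Psi$ be the Taylor series of $\tilde\Psi$ at $0$. It does not involve $\bar z$. In case (i), Lemma \ref{lemlog} and \eqref{equiv} show that $\hat\Psi\ne0$ and that $\hat\Psi$ vanishes on the formal half-branch.

In case (ii), consider $x$ with $|x_1|\ge\ep|x|$. Applying \eqref{exit} and Lemma \ref{lemode} at the time when $|x_1|e^{s/2}=A$, we get $\q T_1(x)\le C|\log|x||$. So $\hat\Psi\ne0$, and its real formal zeros are tangent to the $x_2$-axis. Such a zero exists. Otherwise the Newton--Puiseux theorem, applied to the sum of the squares of the components, would give $\|\tilde\Psi(x)\|\ge|x|^C$ near $0$. This contradicts \eqref{equiv}, since $\q T_1=\infty$ on $\q S$ by \eqref{norm}.

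In both cases, we have a real formal zero $(\hat\gamma(\zeta),\zeta^q)$ of $\hat\Psi$. Then $\hat\gamma$ is a simple root of some derivative $G$, with respect to $z_1$, of some component of $\tilde\Psi$.

\step{Step 3: Exponential flatness}
Let $\partial_{z_1}G$ vanish to order $n$ along $\hat\gamma$, and let $\gamma$ be the truncation of $\hat\gamma$ at a large order $n'>n$. Then
\[
\zeta^{-n-n'}G(\gamma(\zeta)+\zeta^{n'}\xi,\zeta^q)=c'\xi+O(\zeta),\qquad c'\ne0,
\]
is smooth in $(\zeta,\xi)$. The implicit function theorem gives a smooth zero $\xi(\zeta)$, real for real $\zeta$, with $\bar\partial\xi=O(e^{-|\zeta|^{-\delta}})$. The corresponding curve has Taylor series $\hat\gamma$. So the restriction $h(\zeta)$ of $\tilde\Psi$ to this curve vanishes to infinite order at $0$, and $\bar\partial h=O(e^{-|\zeta|^{-\delta}})$.

The Cauchy--Pompeiu formula for $h/\zeta^j$ on the disc of radius $2\varrho$ gives, for $|\zeta|=\varrho$,
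\[
\|h(\zeta)\|\le C2^{-j}+C\sup_{0<t\le2\varrho}(\varrho/t)^je^{-t^{-\delta}}.
\]
If $j$ is the integer part of $\delta(2\varrho)^{-\delta}$, the supremum is attained at $t=2\varrho$. Thus $\|h(\zeta)\|\le Ce^{-c|\zeta|^{-\delta}}$, and \eqref{equiv} concludes the proof.
\end{proof}

\section{The defect of a complex family of solutions}\label{secdef}
We now construct a holomorphic defect along a complexified branch. Unlike in Section \ref{secgev}, the solutions need not be close to a real one.

Let $\eta$ be small, $M_0$ a large constant, $L$ large, $R=\sqrt L\log L$ and $M_0\log L\le\varsigma\le L$. Let $\q U\subset\CC$ be a domain of bounded size, symmetric about $\R$, and let $\q U'$ be the set of its points at distance more than $1/L$ from $\partial\q U$. Consider tame solutions $v^\lambda$ of \eqref{eqv} on $\{|y|\le4R\}\times[-2\sigma,\varsigma]$, and vectors $\mathbf e(\lambda)$ within $\eta$ of $(1,0)$. Both are assumed holomorphic in $\lambda\in\q U$ and real for real $\lambda$. With $\beta=\beta(v^\lambda(0))$, assume that
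\begin{equation}\label{hypdef}
\begin{gathered}
v^\lambda(s)\in\q C_\eta\mbox{ for all }s,\qquad|\beta|\ge e^{-L},\qquad\|\partial_{y_2}v^\lambda(0)\|\le L^{-M_0}|\beta|,\\
\mbox{and for each $\lambda$, either }|\arg\beta|\le\tfrac9{10}\pi\mbox{ or }|\beta|\le L^{-3/2}.
\end{gathered}
\end{equation}
\begin{prop}\label{defect}
There are holomorphic maps $\xi$ and $\Lambda$ on $\q U'$, real for real $\lambda$, with $|\xi|\le e^{-\varsigma/4}$ and $\|\Lambda\|\le1$, such that:\\
(i) For each $\lambda$, the truncated equation has a solution $W$ on $[0,L]$ with
\[
\|v^\lambda(\cdot+\xi\mathbf e,0)-W(0)\|\le\|\Lambda\|+e^{-L}.
\]
For $\sigma\le s\le L$, with $\beta(s)=\beta(W(s))$, it satisfies
\begin{gather}
\|W(s)+\beta(s)h_{2k}(y_1)\|\le C(\eta e^{-s/8}+|\beta(s)|+L^{-1})|\beta(s)|,\label{aper}\\
\begin{aligned}
\beta(s)&=\beta e^{(1-k)s}(1+O(|\beta|+L^{-1}))&&\mbox{if }k\ge2,\\
\beta(s)^{-1}&=(1+O(L^{-1}))\big(\beta^{-1}+4(1+c_p)(1+O(\eta))s\big)&&\mbox{if }k=1.
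\end{aligned}\label{ricc}
\end{gather}
(ii) Let $\lambda$ and $\xi'\in[-\eta,\eta]$ be real. Suppose that $v^\lambda(\cdot+\xi'\mathbf e,0)$ is within $e^{-L}$ of a rotated copy of $v_x(s_*)$, where $s_*\ge M_0\log L$. If $\q T_k(x)\ge s_*+N$ and $N\le L$, then $\|\Lambda(\lambda)\|\le Ce^{-N/12}$.
\end{prop}
\begin{proof}
For $|\xi|\le\eta$, let $g=v^\lambda(\cdot+\xi\mathbf e,0)$, defined by (R4) and cut off outside $|y|\le2R$. Let $W$ be its corrected orbit with horizon $L$ and final value $0$, and $\Psi(\lambda,\xi)$ its defect. The errors of (R2) are negligible, even after multiplication by $e^{CL}/|\beta|$.

\step{Step 1: Choice of the translation}
In $\q C_\eta$, each step multiplies $\beta$ by $e^{(1-k)\sigma}(1+O(\eta^2))$. With Lemma \ref{LP} (i), this shows that $v^\lambda(s)$ and $W(s)$ are $O(|\beta|e^{(1-k+\frac1{100})s})$. So \eqref{small} with $N=\varsigma$ gives $\|\Psi(\lambda,0)\|\le C|\beta|e^{-3\varsigma/10}$.

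By (R4), the first two derivatives of $g$ in $\xi$ are $O(|\beta|)$. Hence the coefficient of $h_{2k-1}(y_1)$ in $\Psi$ is the sum of $-2k\beta\xi$ and a function of $\xi$ with Lipschitz constant $C(\eta+\ep_0)|\beta|$. It has a unique zero $\xi(\lambda)=O(e^{-3\varsigma/10})$, and we put $\Lambda=\Psi(\lambda,\xi(\lambda))$. The same bounds give $\|\Lambda\|\le C\|\Psi(\lambda,\xi')\|$ for all $|\xi'|\le\eta$. Together with \eqref{small}, this proves (ii). From now on, $\xi=\xi(\lambda)$.

\step{Step 2: A one-dimensional orbit}
Let $W^1$ be the corrected orbit of $v^\lambda((y_1,0),0)$. By uniqueness, it does not depend on $y_2$. At step $j$, let $\beta_j=\beta(W^1)$, and let $X_j|\beta_j|$ and $Y_j|\beta_j|$ be the adapted norms of the parts of $W^1$ of degree less than and greater than $2k$. Lemma \ref{LP} (iii) gives $X_j\le C\ep_0(1+Y_j)$. As long as $Y_j\le1$ and $\beta_j$ is small, (R1) gives
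\[
\beta_{j+1}=e^{(1-k)\sigma}\beta_j(1+O(|\beta_j|)),\quad Y_{j+1}\le e^{-\sigma/4}Y_j+C|\beta_j|,\quad X_j\le e^{-\sigma/4}X_{j+1}+C|\beta_j|.
\]
If $k=1$, the identities $h_2^2=h_4+8h_2+8$ and $h_2'^2=4h_2+8$ give more precisely
\[
\beta_{j+1}^{-1}=\beta_j^{-1}+4(1+c_p)\sigma+O(X_j+Y_j+|\beta_j|).
\]
Under either alternative in \eqref{hypdef}, induction gives $|\beta_j|\le C|\beta|$ and $Y_j\le C\eta$ up to time $L$. Summing $Y$ forward and $X$ backward from its final value $0$, we obtain \eqref{aper} and \eqref{ricc} for $W^1$.

In particular, either $|\arg\beta_j|\le\frac{19}{20}\pi$ for all $j$, or $|\beta_j|R^2=o(1)$ for all $j$. Let $s\ge2\log R+\sigma$ and $A\le|y_1|\le R$. The curve $s'\mapsto y_1e^{(s'-s)/2}$ passes through $\pm A$ at a time $s'\ge s-2\log R$. Applying \eqref{exit} and Lemma \ref{lemode} from that time, we see that $W^1$ is tame at $(y_1,s)$. It is also tame for $|y_1|\le A$, by \eqref{aper}.

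\step{Step 3: Conclusion}
The data of $W$ and $W^1$ differ by $O(L^{-M_0/4}|\beta|)$, and $\sum|\beta_j|\le C\log L$. Lemma \ref{LP} (ii), with a continuity argument along the segment joining the data, gives
\[
\|W(s)-W^1(s)\|\le L^{C-M_0/4}|\beta|e^{(1-k)s}.
\]
For large $M_0$, this proves \eqref{aper} and \eqref{ricc}. By (R3), $W$ is in the holomorphic range for $|y|\le R$: compare it with $v^\lambda$ when $s\le2\log R+2\sigma$, and with $W^1$ afterwards.

Lemma \ref{dbar} and implicit differentiation now show that $\bar\partial\xi$ and $\bar\partial\Lambda$ are $O(e^{-2L})$ on $\q U'$. Subtracting their Cauchy transforms makes $\xi$ and $\Lambda$ holomorphic, and preserves the symmetry and all the estimates.
\end{proof}

\section{Lower bounds by arbitrary powers when $m\ge4$}\label{secPL}
The goal of this section is the following estimate.
\begin{prop}\label{allK}
For every real half-branch $\gamma$ and every $K>0$, we have $\q T_\gamma(r)\ge r^{-K}$ for small $r$.
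\end{prop}
Let $K_*$ be the supremum of the exponents for which this holds. It is positive by Proposition \ref{gev}. Assume by contradiction that it is finite. We take $K$ slightly larger than $K_*$, $\theta$ slightly larger than $\pi/(2K_*)$, and $B$ large. We let
\[
\q U=\{|\Re\lambda|<B,\ |\Im\lambda|<\theta\},\qquad\zeta=re^\lambda,\qquad x_0=Z(r).
\]
We proceed in 4 steps:\\
- In Step 1, we transport holomorphic approximations of $u$ along complex surfaces.\\
- In Step 2, we construct surfaces which follow the roots of $F$.\\
- In Step 3, we use them to reach the point $Z(\zeta)$ for all $\lambda\in\q U$.\\
- In Step 4, we apply the Phragm\'en--Lindel\"of principle.

\step{Step 1: Transport of holomorphic approximations}
Let $D=u-u^F$. A family $(z(\lambda),\tau(\lambda))$, real for real $\lambda$, is \emph{$K$-accessible} if there is a holomorphic function on $\q U$, of size $O(r^M)$, which for real $\lambda$ is real and within $\exp(-r^{-K})$ of $D(z(\lambda),\tau(\lambda))$. We call this function an approximant. Let
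\[
\q Z_K=\{(x,\tau)\;|\;|x-x_0|^2\le\tau r^{-K}\}.
\]
\begin{lem}\label{transport}
Let $r^E\le\tau_b<\tau_a\le r^{1/2}$. Let $X_\lambda:\R^2\to\CC^2$ and $\tm_\lambda:[\tau_b,\tau_a]\to\CC$ be uniformly bi-Lipschitz, holomorphic in $\lambda$ and real for real $\lambda$, with $|\tm_\lambda(\tau)|\asymp\tau$. Assume that $X_\lambda(x)=x$ for $|x|\ge Cr$, that $\tm_\lambda(\tau)=\tau$ for $\tau\ge r^{K+1}/4$, and that
\begin{equation}\label{chord}
\Re\frac{(X_\lambda(x)-X_\lambda(x'))^2}{\tm_\lambda(\tau')-\tm_\lambda(\tau)}\ge c\,\frac{|x-x'|^2}{\tau'-\tau}\quad\mbox{for }\tau'>\tau.
\end{equation}
Suppose that for $(x,\tau)\in\q Z_K$ with $|x|\le r^{1/2}$, the points $(X_\lambda(x),\tm_\lambda(\tau))$ are regular, and $K$-accessible when $\tau=\tau_a$. Then, for every $K'<K$, they are $K'$-accessible for $(x,\tau)\in\q Z_{K'}$ with $|x|\le r^{1/2}$.
\end{lem}
\begin{proof}
Cut $D$ off between $|x|=2r^{1/2}$ and $|x|=3r^{1/2}$. By \eqref{real}, it solves
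\[
-\partial_\tau D=\Delta D+\mathbf 1_{\{|x|\le r^{1/2}\}}\q N(x,\tau,D)+S,
\]
where $S=O(r^M)$ is a known function supported in $|x|\ge r^{1/2}$, and $\q N$ is $(u^F)^p[(1+D/u^F)^p-1]$ minus the residual of $u^F$. At regular points and for $|D|\le\frac12$, $\q N$ is holomorphic, is $O(r^M)$ at $D=0$, and is $C/|\tau|$-Lipschitz in $D$.

For real $\lambda$, write Duhamel's formula and change variables by $(X_\lambda,\tm_\lambda)$. Multiply the data and both source terms by $\mathbf 1_{\q Z_K}$, and replace the data by their approximants. The resulting integral equation makes sense for all $\lambda\in\q U$. Indeed, $S$ is now evaluated only at points and times which do not depend on $\lambda$.

By \eqref{chord}, the kernel is bounded by that of $Ce^{C(\tau'-\tau)\Delta}$. For large $C'$, the equation is therefore a contraction in the norm $\sup\tau^{C'}|D|$. Its solution is holomorphic in $\lambda$ and is $O(r^{M-C'E})$.

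It is also a contraction in the norm $\sup\tau^{C'}e^{-c'|x-x_0|^2/\tau}|D|$, if $c'$ is small. In this norm, our modifications have size $O(r^{-C}\exp(-c'r^{-K}))$ for real $\lambda$. On $\q Z_{K'}$, the weight costs only $r^{-C}\exp(c'r^{-K'})$. This proves the lemma.
\end{proof}
We make three observations. First, when $\tau_a=r^{1/2}$ and the initial time is real, the hypothesis at $\tau_a$ follows from (R4), \eqref{real} and the two-constants theorem. Second, where $(X_\lambda,\tm_\lambda)$ is a complex parabolic similarity, $u^F$ plus the approximant solves \eqref{equ} exactly, by analytic continuation from real $\lambda$. Third, the same contraction works on an admissible set, without $\mathbf 1_{\q Z_K}$, and gives an exact extension:
\begin{equation}\label{exact}
\begin{gathered}
\mbox{if $\Omega\subset\{|z|\le Cr\}$ is admissible and $\Omega\times[\tau_b,r^{1/2}]$ is regular,}\\
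\mbox{then $u$ extends holomorphically to $\Omega$ at these times, with $u-u^F=O(r^M)$.}
\end{gathered}
\end{equation}
Each use of Lemma \ref{transport} lowers $K$ by an arbitrarily small amount. We keep the same letter.

\step{Step 2: Surfaces which follow the roots}
By symmetry, we state bounds on arguments for $\Im\lambda\ge0$. The number $\ep>0$ is arbitrarily small. Let $\nu\ge1$ with $2\nu\theta<\pi$. Choose $\nu'\in(\nu,\nu+1]$ such that no $a_i-a_j$ and no $b_j$ has order in $(\nu,\nu')$.

In each cone of Section \ref{secF}, group together the $a_j$ whose differences have order greater than $\nu$. Choose one \emph{knot} in each group, with $\gamma$ among the knots, and add the two edges $\pm\ep_1x_2$ as knots. Let $H(\cdot\,;x_2,z_2)$ be the piecewise affine map sending $a(x_2)$ to $a(z_2)$ for each knot $a$. Let $0\le\chi\le1$ be radial, equal to $1$ for $r/2\le|x|\le2r$, and supported where $|x|\asymp r$. Once $B$ is fixed, we take $|x||\nabla\chi|$ as small as needed. Define
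\[
X^\nu_\lambda(x)=\big(H(x_1;x_2,e^{\lambda\chi}x_2),\,e^{\lambda\chi}x_2\big)\mbox{ in the cones},\qquad X^\nu_\lambda(x)=e^{\lambda\chi}x\mbox{ elsewhere}.
\]
Between consecutive knots whose difference has order $n\in[1,\nu]$, the slope of $H$ is $e^{n\lambda\chi}(1+o(1))$. Since $a_j'=o(1)$, the differential of $X=X^\nu_\lambda$ is, up to an arbitrarily small error, $\operatorname{diag}(e^{n\lambda\chi},e^{\lambda\chi})$ in the frame of the cone, and $e^{\lambda\chi}\operatorname{Id}$ outside the cones. It follows that
\begin{equation}\label{chord2}
|(X(x)-X(x'))^2|\asymp|x-x'|^2,\qquad-\ep\le\arg(X(x)-X(x'))^2\le2\nu\theta+\ep.
\end{equation}
For $|x-x'|\le cr$, this is seen by integrating along the segment, which meets the deformed part of at most one cone. For longer segments, use $X=e^{\lambda\chi}x+o(r)$ and integrate the differential of $e^{\lambda\chi}x$.

Next, evaluate \eqref{fact} at $z=X(x)$, for $x$ in the support of $\chi$. Outside the cones, take $Q_j=e^{2\lambda\chi}|x|^2$. In all cases, $|U|\asymp1$ and $\arg U=o(1)$. Let $\tilde Q_j=|z_1-a_j(z_2)|^2+|b_j(z_2)|^2$ for the nontrivial factors, $\tilde Q_j=|Q_j|$ for the others, and $\tilde F=\prod\tilde Q_j$. Each $\tilde Q_j$ is $O(r^2)$ and there are at least two factors. Hence
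\begin{equation}\label{maj}
|F|\le C\tilde F+O(r^M),\qquad|\nabla F|^2\le Cr^2\tilde F+O(r^M).
\end{equation}
We claim that
\begin{equation}\label{argQ}
\mbox{if }\tilde Q_j=r^n\mbox{ with }n\le2\nu'-\ep,\mbox{ then }|Q_j|\asymp\tilde Q_j\mbox{ and }-\ep\le\arg Q_j\le\min(n,2\nu)\theta+C\ep.
\end{equation}
Indeed, replacing $a_j$ by its knot $a$ is a negligible change $O(r^{\nu'})$. Then $z_1-a(z_2)$ is $x_1-a(x_2)$ times an average of slopes of $H$. Intervals between knots of order greater than $n/2+\ep$ contribute negligibly, and the other slopes have argument at most $\min(n/2+\ep,\nu)\theta+o(1)$. In the same way, $b_j$ is either negligible or of order at most $\min(n/2+\ep,\nu)$. The two squares in $Q_j$ thus lie in a sector of opening less than $\pi$, which proves \eqref{argQ}. For the factor $Q_1=(z_1-\gamma(z_2))^2$, no restriction on $n$ is needed, because $\gamma$ is a knot.

\step{Step 3: Reaching the complex branch}
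We show that, for a suitable $\mu=\mu(\lambda)$ and every large $E$, the points
\begin{equation}\label{goal}
\big(Z(\zeta)+(\mu\tau)^{1/2}\rot(\zeta)y,\ \mu\tau\big),\qquad|y|^2\le r^{-K},\quad r^{2E}\le\tau\le r^{E-1},
\end{equation}
are regular and $K$-accessible, with approximants which solve the equation. Put
\[
Y_\lambda(x)=Z(\zeta)+\mu^{1/2}\rot(\zeta)\rot(r)^{-1}(x-x_0).
\]

\noindent\textbf{Case 1: $K_*<2$.} Take $K<2$, $\mu=1$ and real time. Let $X=x+\chi_1(Y_\lambda-x)$, where $\chi_1$ cuts off at a large multiple of $r$. Then $X-x$ has a small Lipschitz constant, and \eqref{chord} holds. On the deformed part of $\q Z_K$, \eqref{tay} and $|D^2F|\le Cr^2$ give $|F|\le Cr^{2-K}\tau$ and $|\nabla F|^2\le Cr^{4-K}\tau$. These points are regular, and Lemma \ref{transport} applies from $\tau_a=r^{1/2}$.

\smallskip\noindent\textbf{Case 2: $K_*\ge2$.} Take
\[
\nu=K_*/2,\qquad\mu=e^{\nu\lambda},\qquad\tau_1=r^{2\nu+3/2},\qquad K<2\nu'.
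\]
Note that $\nu\theta$ is slightly larger than $\pi/4$. We apply Lemma \ref{transport} twice, and describe the later times first.

\emph{Times $\tau\le\tau_1$.} Let $\tm=\mu\tau$ and $X^*=X^\nu+\chi_2(Y_\lambda-X^\nu)$. Here $\chi_2$ is a logarithmic cut-off of $d=|x-x_0|$, equal to $1$ for $d\le r^{K+3}$ and to $0$ for $d\ge r^{K+2}$. Up to $o(1)$, $DX^*$ is a convex combination of $DX^\nu$ and $\mu^{1/2}\operatorname{Id}$. So \eqref{chord2} persists. The quotient in \eqref{chord} has argument at most $\nu\theta+\ep<\pi/2$ in modulus, as required.

Let us check regularity on $\q Z_K$. At real points, it follows from Step 3 of Section \ref{secF}. If $\tilde F\le r^\ep\tau$, it follows from \eqref{maj}. Otherwise, $\tilde F\ge r^{K+\ep}d^2$.

In the cone of $\gamma$, we have $\tilde Q_1\le Cd^2$. So the product of the other $\tilde Q_j$, and hence each of them, is at least $cr^{K+\ep}$. Elsewhere $d\asymp r$, so $\tilde F\ge cr^{K+2+\ep}$, and every $\tilde Q_j$ is at least $cr^{K+\ep}$. In both situations, \eqref{argQ} gives
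\[
|F|\asymp\tilde F,\qquad-C\ep\le\arg F\le(2\nu+K)\theta+C\ep.
\]
Thus $|\arg(F/\mu)|\le\frac45\pi$, and regularity follows from \eqref{maj}.

The modification by $\chi_2$ does not affect this argument. It moves points by $O(r^{\nu'})$. Moreover, on the support of $\chi_2$, we have $z_1-\gamma(z_2)=\varkappa(x_1-\gamma(x_2))+O(d^2/r)$, with $\varkappa$ in the same sector as the slopes. Either the last term is relatively small, or $\tilde F\le d^4r^{-3}\le r\tau$.

\emph{Times $\tau\ge\tau_1$.} It remains to show that each initial point $(X^*_\lambda(x_*),\mu\tau_1)$ of the previous argument is accessible. If $\nu=1$, let $X^0$ be the identity. If $\nu>1$, let $X^0=X^{\nu_0}$, where $\nu_0<\nu$ is so close to $\nu$ that we may take $\nu_0'=\nu$, and choose $\theta$ such that $2\nu_0\theta<\pi/2$. In both cases, $X^*-X^0=O(r^\nu)$. We use the surface
\[
X^0+\chi_1\,\big(X^*(x_*)-X^0(x_*)\big),
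\]
where $\chi_1$ cuts off at a large multiple of $r$ and equals $1$ on the support of $\chi$. We let $\tm(\tau)=\tau$ for $B_1\tau_1\le\tau\le r^{1/2}$, and take $\tm$ affine on $[\tau_1,B_1\tau_1]$ with $\tm(\tau_1)=\mu\tau_1$. For large $B_1$, $\tm'$ is close to $1$, and \eqref{chord} follows from \eqref{chord2}.

Since $r^\nu=o(\tau_1^{1/2}/r)$, it suffices by \eqref{shift} to check regularity on $X^0$. Only the deformed points with $\tilde F\ge r^\ep\tau_1$ need an argument. There, each $\tilde Q_j$ is at least $cr^{2\nu-1/2+\ep}$. So \eqref{argQ} gives $|F|\asymp\tilde F$ and
\[
-C\ep\le\arg F\le(2\nu+\tfrac32)\theta+C\ep\le\tfrac9{10}\pi.
\]
As $0\le\arg\tm\le\nu\theta$, these points are regular. Lemma \ref{transport} applies, and \eqref{goal} is proved.

\step{Step 4: The Phragm\'en--Lindel\"of argument}
Choose $\pi/(2\theta)<K_-<K_*<K_+<K$, and let $L=r^{-K_+}$ and $\varsigma=E|\log r|$, with $E$ large. In similarity variables, with $\tau=r^Ee^{-s}$, the approximants at the points \eqref{goal} give a holomorphic family $v^\lambda$ of solutions of \eqref{eqv}, within $O(r^M)$ of $v^F$.

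The first line of \eqref{hypdef} follows from \eqref{coneF}. If $k\ge2$, or if $k=1$ and $n_0>\frac85K_*$, then $|\beta|\le L^{-3/2}$. Otherwise, $|\arg\beta|\le n_0\theta+o(1)\le\frac9{10}\pi$. By \eqref{tay}, $v^\lambda=-\log(1+\beta y_1^{2k})+o(1)$ and $\nabla v^\lambda=o(1)$, so $v^\lambda$ is tame. We apply Proposition \ref{defect} with $\mathbf e=\rot(\zeta)^{-1}(1,0)$.

For real $\lambda$ and $r^{-\delta}\le N\le L$, we obtain
\begin{equation}\label{equiv2}
\q T_\gamma(re^\lambda)\ge N\ \Rightarrow\ \|\Lambda(\lambda)\|\le e^{-cN},\qquad\quad\|\Lambda(\lambda)\|\le e^{-N}\ \Rightarrow\ \q T_\gamma(re^\lambda)\ge cN,
\end{equation}
with $c$ independent of $B$. The first implication follows from Lemma \ref{lemlog} (ii) and Proposition \ref{defect} (ii). For the second, take $x=Z(\zeta)+(\mu r^E)^{1/2}(\xi,0)$ and $s_*=-\log(\mu r^E)$. Lemma \ref{lemlog} (i) gives $\q T_k(x)\ge s_*$. Afterwards, $\|v_x(\rot\,\cdot,s_*+s)-W(s)\|\le Ce^{Cs-N}$, and $W$ is controlled by \eqref{aper} and \eqref{ricc}.

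Let $\Theta(r)=\inf_{[r/e,r]}\q T_\gamma$ and $B'=B-3$. Seen from $[-1,0]$, the harmonic measure of $[-B'-1,-B']$ in $\q U'$ is at least $ce^{-\pi B'/(2\theta)}$, with $c$ independent of $B$. Apply this to the subharmonic function $\log\|\Lambda\|\le0$, and fix $B$ large. By \eqref{equiv2}, for all small $r$,
\[
\Theta(r)\ge e^{-K_-B'}\min\big(\Theta(re^{-B'}),\,r^{-K_+}\big).
\]
Since $K_-<K_*$, we have $e^{-jK_-B'}\Theta(re^{-jB'})\to\infty$ as $j\to\infty$. Iterating, we get $\Theta(r)\ge e^{-K_-B'}r^{-K_+}$. This contradicts $K_+>K_*$ and proves Proposition \ref{allK}.\qed

\section{Propagation along the branches}\label{secprop}
We now work on thin complex domains, but for arbitrarily long times. We rescale a small square so that it becomes $|x|_\infty\le4$. In this section, $\tau$, $s$ and exit times are expressed in the new units.

\subsection{The induction hypothesis}
Let $C_*$ be a constant, let $\ep,c_1,\eta$ be small, and let $s_0$ be large in terms of all these. Put $s_n=2^ns_0$ and $\mathsf g=e^{-s_0/10}$. We are given finitely many functions $\gamma_{j,0}=o(1)$, holomorphic in $|\zeta|<2$ and real on the real axis. Each difference of two of them has modulus at least $10\mathsf g$, and this modulus varies by a factor at most $C_*$. Some of these curves are \emph{active} and carry an integer $k=k_j$. The others are never modified. Define
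\[
\q D(\varrho)=\{\zeta\;|\;|\Im\zeta|<\ep(\varrho-|\Re\zeta|)\},\qquad\varrho_n(s)=\tfrac34+\tfrac{10}{s_n}+\tfrac1s.
\]
We will construct holomorphic functions $\gamma_{j,n}$ on $\q D(\frac34+\frac{15}{s_n})$, real on the real axis, with
\begin{equation}\label{incr}
|\gamma_{j,n+1}-\gamma_{j,n}|\le e^{-3s_n/2}.
\end{equation}
For each of them, $Z$, $\mathsf m$ and $\rot$ are defined as in Section \ref{secF}.

At stage $n$, let $H(\cdot\,;x_2,z_2)$ be the piecewise affine map which is the identity for $|x_1|\ge1$ and sends $(\gamma_{j,n}\pm\mathsf g\mathsf m_{j,n})(x_2)$ to $(\gamma_{j,n}\pm\mathsf g\mathsf m_{j,n})(z_2)$. It is the identity when $z_2=x_2$. Let $\Omega_n(s)$ be the set of points
\begin{equation}\label{Om}
\big(H(x_1;x_2,z_2),z_2\big)+\min(1,3-|x|_\infty)\,\mathbf d,\qquad z_2=x_2+it\min\big(\varrho_n(s)-|x_2|,\,2-|x_1|\big)_+,
\end{equation}
where $|x|_\infty<3$, $t\in[-\ep,\ep]$, and $\mathbf d\in\CC^2$ with $|\mathbf d|<c_1(1+2^{-n})e^{-s/2}$.

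The slopes of $H$ are $1+O(\ep)$. So, for fixed $t$ and $\mathbf d$, \eqref{Om} defines a contour, and $\Omega_n(s)$ is admissible. These sets decrease with $s$. By \eqref{incr} and Cauchy's estimates, $\Omega_{n+1}(s)\subset\Omega_n(s)$ for $s_{n+1}\le s\le s_{n+1}+\sigma$.

For an active curve, the point $z=Z(\zeta)+\sqrt\tau\,\rot(\zeta)y$ satisfies
\begin{equation}\label{disc}
z_1-\gamma(z_2)=\sqrt\tau\,\mathsf m(z_2)y_1+O(\tau|y|^2).
\end{equation}
Thus, for real $y$ with $|y|\le s^C$, it is within $o(\sqrt\tau)$ of a point \eqref{Om} with $\mathbf d=0$. Conversely, such points near the curve are within $o(\sqrt\tau)$ of $Z(\zeta)+\sqrt\tau\,\rot(\zeta)(y_1,0)$, for some $\zeta$ and some real $y_1$. We write
\[
v^\zeta(y,s)=V\big(Z(\zeta)+\sqrt\tau\,\rot(\zeta)y,\tau\big)+\log\tau,\qquad\beta=\beta(v^\zeta(s)).
\]

\smallskip\noindent$(H_n)$ For $s_n\le s\le4s_n$, $V$ is holomorphic and tame on $\Omega_n(s)$. For each active curve $\gamma_{j,n}$ and $\zeta\in\q D(\varrho_n(s)+s^{-3})$, we have $v^\zeta(s)\in\q C_{C\eta}$, $|\beta|\ge e^{-Cs}$ and $|\arg\beta|\le\pi/4$. If $s\ge\frac32s_n$, then $v^\zeta(s)\in\q C_\eta$.

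\smallskip\noindent We assume $(H_0)$, with the better bounds $e^{-C_*s}\le|\beta|\le\eta^3$ and $|\arg\beta|\le\pi/8$. We also assume that the remaining points are already in the ODE regime.

\smallskip\noindent$(O)$ Let $z\in\Omega_0(s_0)$, with $|\Re z_2|\le1$ and $|z_1-\gamma_{j,0}(z_2)|\ge\frac A2e^{-s_0/2}$ for all active $j$. On every contour in $\Omega_0(s_0)\cup\R^2$ through $z$, the hypothesis of Lemma \ref{lemode} holds at time $s_0$, with $|\arg g|\le\pi/2$ and $|g|\ge e^{-C_*s_0}$.

\smallskip\noindent Finally, for an exponent $P=P(\ep)$ fixed below, we consider the following condition on real points.

\smallskip\noindent$(T_n)$ There is an interval $I\subset[-\frac12,\frac12]$ with $|I|\ge e^{-s_n}$ such that, for each active $j$ and $\zeta\in I$, some $x=(x_1,\zeta)$ with $|x_1-\gamma_{j,0}(\zeta)|\le\mathsf g/2$ has $\q T_{k_j}(x)\ge2s_n^P$.

\begin{prop}\label{propag}
If $(T_0),\dots,(T_n)$ hold, the curves can be chosen so that \eqref{incr} and $(H_1),\dots,(H_{n+1})$ hold. Moreover:\\
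(i) If $|I|\ge\frac1{10}$ in $(T_n)$, then the real points $x$ of an active $\gamma_{j,n+1}$ with $|x_2|\le\frac12$ satisfy
\[
\|v_x(s)\|\le C|\beta(v^{x_2}(s_1))|e^{(1-k)(s-s_1)}\quad\mbox{for }s_1\le s\le cs_n^P.
\]
(ii) If all the $(T_n)$ hold, then $\q S\cap\{|x|_\infty\le\frac12\}$ is the union of the graphs of the active limits $\gamma_{j,\infty}$. These functions are holomorphic on $\q D(\frac34)$, and the profile order on the $j$-th graph is $2k_j$.
\end{prop}

\subsection{Proof of Proposition \ref{propag}}
Assume $(H_0),\dots,(H_n)$ and $(T_n)$. We proceed in 4 steps.

\step{Step 1: The cone condition implies tameness}
Suppose that, up to time $s$, $V$ is in the holomorphic range on our decreasing family of domains, and that the conditions on $v^\zeta$ hold. We show that $V$ is tame at time $s$ at every point $z$ of the form \eqref{Om}.

If $z_2=x_2$ in \eqref{Om}, this follows from \eqref{eqV} and (R4), since $c_1$ is small. If $z$ is covered by $(O)$, it follows from Lemma \ref{lemode}. Otherwise, $x_1=(\gamma+t'\mathsf m)(x_2)$ for an active curve, with $|t'|\le Ae^{-s_0/2}$. By (R4) and the two-constants theorem,
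\begin{equation}\label{cplx}
|v^\zeta+\beta h_{2k}(y_1)|\le C\eta^{1/2}|\beta|e^{2\varpi|y|^2}\quad\mbox{for }|\Im y|\le5c_1,\ |y|\le Cs,
\end{equation}
and the same holds for the gradient. This gives tameness if $|t'|\le Ae^{-s/2}$.

In the remaining case, let $s'\le s$ be the time at which $|t'|=Ae^{-s'/2}$. Consider the contour \eqref{Om} through $z$, in similarity variables centered at $z$ at time $s'$. By \eqref{disc} and \eqref{incr}, its part $|y|\le s'$ is covered by \eqref{cplx}, for values of $\zeta$ within $Cs'e^{-s'/2}$ of one another. For these values, $\beta$ varies by a factor $1+o(1)$, by the Schwarz--Pick lemma and $\Re\beta>0$. The part $|y|\ge s'$ is negligible, since $|\beta|\ge e^{-Cs'}$.

So \eqref{exit} holds on the contour, with $\eta^{1/2}$ in place of $\eta$ and $C\varpi$ in place of $2\varpi$. Lemma \ref{lemode}, from time $s'$, shows that $V$ is tame at $z$.

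On the real plane, Lemma \ref{lemode} applies for all later times. Hence:
\begin{equation}\label{away}
\begin{gathered}
\mbox{a real point with $|x|_\infty\le\frac12$, at distance at least $2Ae^{-2s_n}$ from the}\\
\mbox{active curves $\gamma_{j,n}$, is not in $\q S$ and has exit time at most $Cs_n$.}
\end{gathered}
\end{equation}

\step{Step 2: The new curves}
We apply Proposition \ref{defect} to each active family $v^\zeta$, with initial time $s_{n+1}$ and
\[
\q U=\q D(\tfrac34+\tfrac9{s_n}),\qquad\varsigma=2s_n,\qquad L=s_n^P,\qquad\mathbf e=\rot^{-1}(1,0).
\]
We have $\partial_\zeta v^\zeta=\tau^{-1/2}\mathsf m\,\partial_{y_2}v^\zeta+(\rot^{-1}\rot'y)\cdot\nabla v^\zeta$. Cauchy's estimate in $\zeta$ thus gives $\|\partial_{y_2}v^\zeta\|\le\sqrt\tau L^C|\beta|$. The other hypotheses are contained in $(H_n)$. We set $\gamma_{j,n+1}=\gamma_{j,n}+e^{-s_n}\xi$, which satisfies \eqref{incr}.

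By \eqref{away}, the points in $(T_n)$ are within $Ce^{-2s_n}$ of $\gamma_{j,n}$. So Proposition \ref{defect} (ii) gives $\|\Lambda\|\le Ce^{-L/12}$ on $I$. Seen from $\q D(\frac34+\frac{15}{s_{n+1}})$, the harmonic measure of $I$ in the rhombus $\q D(\frac34+\frac8{s_n})$ is at least $cs_n^{-P_0}/\log(2/|I|)$, where $P_0$ depends only on the angles of the rhombus. We fix $P=P_0+4$. Then
\begin{equation}\label{tiny}
\|\Lambda\|\le e^{-s_n^2}\quad\mbox{on }\q D(\tfrac34+\tfrac{15}{s_{n+1}}).
\end{equation}

\step{Step 3: Continuation of the solution}
For $s_{n+1}\le s\le s_{n+1}+\sigma$, the assertions of $(H_{n+1})$ follow from $(H_n)$ and \eqref{incr}. Suppose that they hold up to time $s-c$, with $s\le4s_{n+1}$ and $c$ as in (R5). Then $V$ remains in the holomorphic range on $\Omega_{n+1}(s-c)$ until time $s$.

Since $\varrho_{n+1}(s-c)-\varrho_{n+1}(s)\ge cs^{-2}$, \eqref{disc} shows that $v^\zeta$ is defined on $|y|\le s^P$ until time $s$, for all $\zeta\in\q D(\varrho_{n+1}(s)+s^{-3})$. By \eqref{tiny}, (R1) and (R2), it is within $e^{-cs_n^2}$ of the orbit $W$ of Proposition \ref{defect} (i), when written in the frame of stage $n$. The two frames differ by $O(e^{-s_n})$, which by (R4) has a negligible relative effect.

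Thus \eqref{aper} and \eqref{ricc} hold for $v^\zeta$. The first gives the cone conditions. The second preserves the bounds on $|\beta|$ and $\arg\beta$ through all stages. Indeed, the relative errors $O(L^{-1})$, and $O(|\beta|)$ when $k\ge2$, have a small sum over $n$. When $k=1$, the increments of $\beta^{-1}$ have argument $O(\eta)$.

Step 1 now gives tameness on $\Omega_{n+1}(s)$. After finitely many repetitions, $(H_{n+1})$ is proved.

\step{Step 4: Proof of (i) and (ii)}
If $|I|\ge\frac1{10}$, its harmonic measure seen from $[-\frac12,\frac12]$ is bounded below, so $\|\Lambda\|\le e^{-cL}$ there. By (R1), the real solution follows $W$ for a time $cL$, which gives (i) for $s\ge s_{n+1}$. For $s\in[s_i,s_{i+1}]$ with $i\le n$, the point $x$ is within $o(\sqrt\tau)$ of $\gamma_{j,i}$, and (i) follows from $(H_i)$ and \eqref{ricc}.

If all the $(T_n)$ hold, the same remark shows that, at a real point of $\gamma_{j,\infty}$, $v_x$ tends to $0$ with dominant mode $h_{2k_j}$. So this is a blow-up point of order $2k_j$. All other points are excluded by \eqref{away}.\qed

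\section{Geometry of the blow-up set}\label{secend}
We can now prove Theorem \ref{main} and Corollary \ref{cor}.

\subsection{The case $m\ge4$}
\step{Step 1: Initialization}
Fix one of the cones of Section \ref{secF} which contains a real half-branch. Center the square of Section \ref{secprop} at $(0,r)$, with unit of length $\ep_2r$, where $\ep_2\ll\ep_1$. The curves $\gamma_{j,0}$ are the distinct $a_j$, rescaled, and the active ones are the real half-branches. Take $s_0=E|\log r|$, with $E$ so large that the rescaled gaps and nonzero $|b_j|$ exceed $10\mathsf g$, and $E\gg M_1$.

At the points \eqref{Om} with $\mathbf d=0$, we have $z_1-a_j(z_2)=(1+O(\ep))(x_1-a_j(x_2))$ for every $j$. By \eqref{fact}, $F(z)=(1+O(\ep))F(x)+O(r^M)$, and \eqref{maj} holds. With \eqref{shift}, this shows that $\Omega_0(s)$ consists of regular points up to time $s$. The same is true with $\varrho_0$ replaced by $1$. Therefore \eqref{exact} and \eqref{coneF} give $(H_0)$.

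For $(O)$, take $g=F(z)/\tau$, computed in the original units. If $|g|\ge1$, regularity gives $v=-\log(1+g)+o(1)$ at $z$, and $\nabla v=o(1)$ nearby, which suffices. If $|g|\le1$, note that each factor $z_1-a_j\pm ib_j$ has modulus at least $cA\sqrt\tau$. So $|\partial^\alpha F(z)|\le C|F(z)|(A\sqrt\tau)^{-|\alpha|}$. The terms of $V^F$ which contain logarithms have an extra factor $O(r^\delta)$. Hence $\|v+\log(1+g)\|\le C|g|/A$, and $(O)$ holds.

\step{Step 2: The exit times are infinite}
Let $\Theta(r)$ now denote the infimum of $\q T_\gamma$ over $[r,(1+\ep_2/10)r]$ and over the real half-branches of the cone. By Proposition \ref{allK}, it exceeds every power of $1/r$.

Given a finite $N$ with $1/r\le N\le\Theta(r)$, let $n$ be the largest integer such that $4s_n^P\le N$. Then $(T_0),\dots,(T_n)$ hold with $I=[0,\frac1{10}]$. Use Lemma \ref{lemlog} (i) until time $s_1$, and Proposition \ref{propag} (i) with \eqref{coneF} afterwards. We obtain $\q T_\gamma\ge cN$ on $[(1-\ep_2/2)r,(1+\ep_2/2)r]$. This proves the Harnack inequality
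\[
\Theta\big((1+\ep_2/4)r\big)\ge c\,\Theta(r)\quad\mbox{for all small }r,
\]
with $c$ independent of $r$. Hence $\Theta(r)\ge c^j\Theta((1+\ep_2/4)^{-j}r)$ for all $j$. The right-hand side tends to infinity by Proposition \ref{allK}. So $\Theta(r)=\infty$ for all small $r$.

\step{Step 3: Conclusion}
Proposition \ref{propag} (ii) now applies for every small $r$. Each real half-branch of multiplicity $2k$ therefore carries exactly one analytic half-arc of blow-up points, all of order $2k$. By \eqref{norm} and Lemma \ref{lemlog} (ii), there are no other blow-up points near $0$.

By the same lemma, the half-arc differs from long truncations of its formal series by $O(r^M)$. It extends holomorphically, and stays bounded, on discs of radius $cr$. The two-constants theorem and Cauchy's estimates show that the expansion may be differentiated any number of times.

A real irreducible branch of $\hat F$ has a primitive parametrization $(\hat\gamma_i(\zeta),\zeta^{q_i})$ in a suitable frame. It consists of two distinct half-branches, $\zeta>0$ and $\zeta<0$, with the same multiplicity $m_i$. The two half-arcs therefore join into an arc with a $C^\infty$ parametrization. Finally, this branch contributes $q_im_i$ to the order $m$ of $\hat F$. This proves Theorem \ref{main} for $m\ge4$.

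\subsection{The case $m=2$}
If $0$ is not isolated, then $l=1$ in \eqref{A2}. Fix a large time $\bar s$ and let $\bar\beta=(p-1)/(4p\bar s)$. Center the square at $0$, with unit of length $c'e^{-\bar s/2}$ for a small $c'>0$. Take the single active curve $\gamma_{1,0}=0$, with $k=1$, and $s_0=\delta_1\log\bar s$ with $\delta_1$ small.

At the original time $\bar s$, \eqref{A2}, (R4) and the two-constants theorem give
\begin{equation}\label{m2}
v=-\bar\beta h_2(y_1)+O(\bar s^{-1-\delta})
\end{equation}
on the complex ball $|z|\le6$. Up to the rescaled time $4s_0$, we have $|y|\le\bar s^{C\delta_1}$ on this ball, so $-\bar\beta h_2(y_1)$ solves \eqref{eqv} there up to $O(\bar s^{-2+C\delta_1})$. By (R1) and (R3), estimate \eqref{m2} persists at real points, with a loss $\bar s^{C\delta_1}$. The contraction which proves \eqref{exact}, with this reference solution in place of $V^F$, extends it to the admissible sets $\Omega_0(s)$, even with $\varrho_0$ replaced by $1$, with a similar loss. For small $\delta_1$, this gives $(H_0)$, and $(O)$ with $g=\bar\beta y_1^2$.

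Take $I=[e^{-s_n},2e^{-s_n}]$. Proposition \ref{gev} (ii) provides points over $I$ whose exit time, in the original units, is at least $ce^{\delta(\bar s/2+s_n)}$. This exceeds $2\bar s+2s_n^P$. So all the $(T_n)$ hold, and Proposition \ref{propag} (ii) shows that $\q S$ is an analytic curve of points of order $2$ near $0$. The proof of Theorem \ref{main} is complete.\qed

\begin{proof}[Proof of Corollary \ref{cor}]
(i) A subsequence lies on one half-arc. On it, $a_{n,1}$ has an asymptotic expansion in powers of $a_{n,2}^{1/q_i}$, with exponents greater than $1$, and $2q_i\le q_im_i\le m(a)$.

(ii) By Theorem \ref{main}, the points near which $\q S$ is not an analytic curve form a closed discrete set, and an even number of half-arcs meet at each of them. So a compact $\q S$ is a finite graph with even degrees. If it has an edge, it contains a Jordan curve. Since $\q S$ has empty interior, its complement is then disconnected.
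\end{proof}

\end{document}
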